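\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\Ex}{\operatorname{Ex}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}

\title{A characterization of the linear forbidden sequences\\ in Davenport--Schinzel theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all forbidden sequences $u$ whose generalized Davenport--Schinzel function $\Ex(u,n)$ is linear. It is $O(n)$ exactly when both $u$ and its reversal can be taken apart by one simple splitting rule. Otherwise it is $\Omega(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function. It follows that linearity is decidable in polynomial time, that it is preserved by doubling letters, and that there are infinitely many minimally nonlinear sequences. We also prove two conjectures of Pettie and Nivasch on sets of forbidden sequences.
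\end{abstract}

\section{Introduction}

A \emph{word} is a finite sequence of letters. We write $|u|$ for the length of $u$, $\|u\|$ for its number of distinct letters, and $u^R$ for its reversal. A \emph{factor} is a contiguous subsequence, a \emph{run} is a maximal factor on one letter, and a \emph{block} is a word of distinct letters. A word $S$ \emph{contains} $u$ if some subsequence of $S$ equals $u$ up to a one-to-one renaming of letters. Otherwise $S$ \emph{avoids} $u$. A word is \emph{$r$-sparse} if equal letters are always at distance at least $r$.

Let $\Ex(u,n)$ be the maximum length of a $\|u\|$-sparse word on at most $n$ letters that avoids $u$. For a set $U$ of words, $\Ex(U,n)$ is defined in the same way, with sparsity $\min_{u\in U}\|u\|$. We call $u$ \emph{linear} if $\Ex(u,n)=O(n)$. It is \emph{minimally nonlinear} if it is not linear but all its proper subsequences are.

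Which words are linear? The question goes back to Adamec, Klazar and Valtr \cite{AKV,KV}; see Klazar's survey \cite{K02}. Pettie \cite[Section 9]{P15} calls it ``the main open problem in the realm of generalized Davenport--Schinzel sequences''.

\subsection*{Previous results}

Hart and Sharir \cite{HS} proved $\Ex(ababa,n)=\Theta(n\alpha(n))$. A word on two letters is linear if and only if it avoids $ababa$ \cite{AKV}. Klazar and Valtr \cite{KV} found two operations that preserve linearity. Pettie \cite{Pmat,Pgeo} proved $\Ex(abcacbc,n)=\Theta(n\alpha(n))$. He also showed that a $2$-sparse word on three letters is linear unless it contains $ababa$, $abcacbc$ or the reversal of the latter. A few more linear families are known, such as concatenations of two permutations; see the account in \cite{P15}.

The general tool for upper bounds has been the \emph{$(r,s)$-formation}, a concatenation of $s$ permutations of the same $r$ letters \cite{K92,N10}. Geneson, Prasad and Tidor \cite{GPT} defined the formation width of $u$ as the least $s$ such that, for some $r$, every $(r,s)$-formation contains $u$. Width at most $3$ implies linearity, and they listed all words of width at most $3$. Linear words, however, can have arbitrarily large width.

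Pettie \cite{Porig} constructed an infinite antichain of nonlinear words. But $ababa$, $abcacbc$ and its reversal were the only words identified as minimally nonlinear, and only a few more were known to exist \cite{CM}.

\subsection*{New results}

\begin{definition}
A \emph{split} of a word $u$ is a factorization
\[
u=A'\,Q'\,a^j\,Q''\,A'',\qquad j\ge0,
\]
such that the \emph{parts} $Q=Q'Q''$ and $A=A'a^jA''$ are nonempty and have no letter in common, and such that the letter $a$ does not occur in $A'$ if $j>0$. A word is \emph{reducible} if it has at most one distinct letter, or has a split whose two parts are reducible.
\end{definition}

Thus a split cuts out a factor whose letters occur nowhere else, except that the factor may enclose an initial stretch $a^j$ of one other letter. For example, the factor $bcb$ splits $abcbcac$ into $bb$ and $accac$. The factor $acca$ then splits $accac$ into $aa$ and $ccc$. The words $ababa$ and $abcacbc$ have no split.

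\begin{theorem}\label{main}
If $u$ and $u^R$ are both reducible, then $\Ex(u,n)=O(n)$. Otherwise $\Ex(u,n)=\Omega(n\alpha(n))$.
\end{theorem}

In particular, no single forbidden word has a growth rate strictly between $n$ and $n\alpha(n)$.

\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}
\item[(a)] Linearity of $u$ is decidable in time polynomial in $|u|$.
\item[(b)] Replacing an occurrence of a letter $a$ by $aa$ preserves linearity.
\item[(c)] Every word in which each letter has at most two runs is linear.
\item[(d)] There are infinitely many minimally nonlinear words. Specifically, for every $t\ge1$ the following word is minimally nonlinear:
\[
M_t=x_1\,b\;\;x_2x_1\;\;x_3x_2\;\cdots\;x_{t+1}x_t\;\;x_{t+1}\,b\,x_{t+1}.
\]
\end{enumerate}
\end{corollary}

Part (b) settles the linear case of the question whether doubling letters can change the extremal function of a word \cite[Section 9]{P15}. In (d), $M_1=abcacbc$ and $M_2=abcadcdbd$. Stringing together overlapping letters in this way is an idea of Pettie \cite{Porig}; the new point is minimality.

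The upper bound holds in a stronger form, in which the two directions are handled by different words.

\begin{theorem}\label{upper}
Let $u$ and $v$ be words such that $u$ and $v^R$ are reducible. There is a constant $C$ such that every concatenation $S$ of $m$ blocks on $n$ letters that avoids both $u$ and $v$ satisfies $|S|\le C(n+m)$. Moreover, $\Ex(\{u,v\},n)=O(n)$.
\end{theorem}

For $v=abcaccbc$ the word $v^R$ is reducible. So $\Ex(\{v,v^R\},n)=O(n)$, although each of the two words is nonlinear. Nivasch \cite[Section 1.1]{N15} conjectured this bound with $ababa$ forbidden as well. The first bound in the next theorem was conjectured by Pettie \cite[Section 9]{P15} and again in \cite{N15}.

\begin{theorem}\label{pair}
$\Ex(\{ababa,abcacbc\},n)=O(n)$, and $\Ex(\{ababa,v,v^R\},n)=O(n)$ for $v=abcaccbc$.
\end{theorem}

Since $\Ex(\{ababa,abcaccbc\},n)=\Theta(n\alpha(n))$ \cite{Porig}, Corollary~\ref{cor}(b) fails for sets of words.

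We do not determine the growth rates of the nonlinear words. Nor do we settle the analogous problem for ordered alphabets, that is, for light $0$--$1$ matrices, where recent progress is due to Geneson and Pettie \cite{GP}. The only outside result used in our proofs is the Hart--Sharir bound $\Ex(ababa,n)=\Omega(n\alpha(n))$.

\section{Preliminaries}

\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item[(a)] Deleting an occurrence, or replacing an occurrence of $a$ by $aa$, preserves reducibility.
\item[(b)] Given any split of $u$, the word $u$ is reducible if and only if both parts are. Every irreducible word has a subsequence with at least two distinct letters and no split.
\item[(c)] If $\|u\|\ge2$ and the last letter of $u$ occurs at most twice, then $u$ has a split in which one part consists of the occurrences of that letter. Every word in which each letter has at most two runs is reducible.
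\end{enumerate}
\end{lemma}

\begin{proof}
(a) Induct on $\|u\|$. Take a split into reducible parts. The modified word has a factorization of the same form with one part modified, and that part is reducible by induction. If it has become empty, the modified word equals the other part.

(b) The parts are subsequences of $u$, so the first claim follows from (a). Hence a shortest irreducible subsequence has no split.

(c) We have $u=Qa$ or $u=Q'aQ''a$, and each of these is a split. By induction, every word in which each letter occurs at most twice is reducible. Now apply (a).
\end{proof}

The next lemma is Klazar's sparsity argument \cite{K92}.

\begin{lemma}\label{sparse}
For every word $u$ and integer $d$ there is $\varepsilon>0$ such that every $\|u\|$-sparse word $S$ avoiding $u$ has a $d$-sparse subsequence of length at least $\varepsilon|S|$.
\end{lemma}

\begin{proof}
Scan $S$, keeping an occurrence unless its letter is among the last $d-1$ kept. A factor of discarded occurrences uses fewer than $d$ letters. Cut it into blocks of length $\|u\|$ and a shorter remainder. Fewer than $|u|$ of these blocks have any given set of letters, since otherwise $S$ contains $u$. So the length of the factor is bounded in terms of $u$ and $d$.
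\end{proof}

\section{The upper bound}

We record the occurrences of letters along paths in a binary tree over the blocks. We then show that every dense family of such paths contains every reducible word.

Fix a word $u_0$. In Sections~\ref{s:chains}--\ref{s:forced}, $S=B_1\cdots B_m$ is a concatenation of possibly empty blocks that avoids $u_0$, and $m$ is a power of two. Constants may depend on $u_0$ but never on $S$.

\subsection{Chains and copies}\label{s:chains}

An \emph{interval} always means a dyadic subinterval of $\{1,\dots,m\}$. Any two intervals are nested or disjoint. We write $I^-$ and $I^+$ for the left and right halves of $I$, and $I<J$ if $I$ lies entirely to the left of $J$. A letter \emph{occurs in $I$} if it occurs in some $B_t$ with $t\in I$.

A \emph{$k$-chain} $c$ consists of a letter $\lambda(c)$, its \emph{label}, and intervals $I_0,\dots,I_k$ such that
\[
I_{i-1}\subseteq I_i^-\quad(1\le i\le k),\qquad
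\lambda(c)\text{ occurs in each of }I_0,I_1^+,\dots,I_k^+.
\]
Its \emph{base} is $I_0$ and its \emph{top} is $I_k$. Its \emph{path} is the set of all intervals $J$ with $I_0\subseteq J\subseteq I_k$. Any nonempty sublist of $I_0,\dots,I_k$, with the same label, is again a chain, called a \emph{subchain}.

A \emph{family} is a set of chains in which any two chains whose lists share an interval have different labels. The \emph{support} $G(\cC)$ of a family $\cC$ is the union of its paths, and its \emph{weight} is
\[
w(\cC)=\sum_{J\in G(\cC)}\sqrt{|J|}.
\]
There are $m/2^h$ intervals of size $2^h$, so
\begin{equation}\label{weight}
|G(\cC)|\le w(\cC)\le 4m.
\end{equation}

A \emph{copy} of a word $z=z_1\cdots z_\ell$ in $\cC$ consists of a chain $c_a\in\cC$ for each letter $a$ of $z$, and intervals $J_1<\dots<J_\ell$, such that:
\begin{itemize}
\item the chains $c_a$ have distinct labels;
\item $J_i$ is contained in the top of $c_{z_i}$, and $\lambda(c_{z_i})$ occurs in $J_i$;
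\item if $z_i$ is the first occurrence of its letter, then $J_i$ is the base of $c_{z_i}$.
\end{itemize}
If there is a copy of $z$, then $S$ contains $z$.

Suppose $\cC'$ arises from $\cC$ by discarding some chains and replacing each of the others by a subchain. Distinct chains give distinct subchains, $\cC'$ is a family, and $w(\cC')\le w(\cC)$. A copy in $\cC'$ \emph{lifts} to a copy in $\cC$: restore the original chains, and shrink the interval of each first occurrence to the original base.

Call $z$ \emph{forced} if there are constants $k,D$ such that every family $\cC$ of $k$-chains with $|\cC|>Dw(\cC)$ has a copy of $z$. By lifting, any larger $k$ and $D$ also work.

\subsection{Gadgets}

Let $g$ be a word, $x$ a letter of $g$, and $r\ge0$ an integer. A chain $c\in\cC$ is \emph{$r$-good} for $(g,x)$ if, for every set $F$ of at most $r$ letters, there is a copy of $g$ in $\cC$ such that
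\begin{itemize}
\item $c_x=c$, and all intervals $J_i$ of the copy lie in the top of $c$;
\item $\lambda(c_a)\notin F$ for every letter $a\ne x$ of $g$.
\end{itemize}
Call $(g,x)$ a \emph{gadget} if for every $r$ there are $k,D$ such that, in every family $\cC$ of $k$-chains, all but at most $Dw(\cC)$ chains are $r$-good.

\begin{lemma}\label{subst}
Let $z=A'xA''$ be forced, where $x$ does not occur in $A'$. Let $(g,x)$ be a gadget such that $g$ and $z$ share only the letter $x$. Then $A'gA''$ is forced.
\end{lemma}

\begin{proof}
Let $k_1,D_1$ be the constants of the gadget for $r=\|z\|$, and let $k_2,D_2$ be those of $z$. Take a family $\cC$ of $(k_1+k_2)$-chains with $|\cC|>(D_1+D_2)w(\cC)$. Each chain has a lower subchain $I_0,\dots,I_{k_1}$ and an upper subchain $I_{k_1},\dots,I_{k_1+k_2}$.

For more than $D_2w(\cC)$ chains, the lower subchain is $r$-good in the family of all lower subchains. The upper subchains of these chains have a copy of $z$. In this copy the first $x$ is assigned the interval $I_{k_1}$ of its chain, which is the top of an $r$-good lower subchain. Replace that interval by a copy of $g$ inside it, taking $F$ to be the set of labels in the copy of $z$. Lifting gives a copy of $A'gA''$ in $\cC$.
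\end{proof}

We need two kinds of gadget. The first comes from the absence of large formations.

\begin{lemma}\label{xyx}
$(xyx,x)$ is a gadget.
\end{lemma}

\begin{proof}
Fix $r$. Put $\ell=|u_0|$ and $k=\ell+1$, and let $\cC$ be a family of $k$-chains. Discard each chain whose base is the base of at most $r+1$ chains of $\cC$. This discards at most $(r+1)w(\cC)$ chains. Let $\cC'$ be the remaining family and $G$ its support. Every interval in $G$ contains the common base of $r+2$ chains, and these chains have distinct labels.

Link each $J\in G$ to $J^+$ if $J^+\in G$. Otherwise link it to $J^-$ if $J^-\in G$. The links partition $G$ into descending sequences, which we call \emph{tracks}. A track whose largest interval has size $2^h$ has at most $h+1$ members.

Fewer than $\|u_0\|$ chains can have the same intervals $I_1,\dots,I_\ell$. Otherwise their labels would give a $(\|u_0\|,\ell)$-formation in $I_1^+<\dots<I_\ell^+$, and this contains $u_0$. So the number of chains with $I_0,\dots,I_\ell$ all on a given track is at most $\|u_0\|(h+1)^\ell\le D'2^{h/2}$, where $D'$ depends only on $u_0$. Summing over the tracks, at most $D'w(\cC)$ chains have $I_0,\dots,I_\ell$ on a single track.

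We show that every other chain $c\in\cC'$ is $r$-good. As its path descends from $I_\ell$ to $I_0$, it fails to follow the link at some interval $J$. The path lies in $G$, so this means that $I_0\subseteq J^-$ and $J^+\in G$. Given $F$, choose a chain with base $V\subseteq J^+$ and label outside $F\cup\{\lambda(c)\}$. Since $J\subseteq I_\ell\subseteq I_k^-$, the intervals $I_0<V<I_k^+$ give the required copy of $xyx$.
\end{proof}

The second gadget puts an arbitrary forced word around the base of a chain, while staying inside the top of that chain. It rests on the following partition.

\begin{lemma}\label{groups}
The support of any family $\cB$ can be partitioned into \emph{groups} $G_Z$, where $Z$ is a member of $G_Z$ that contains all its other members, so that:
\begin{enumerate}
\item[(i)] for every $V\in G_Z$, some chain of $\cB$ has both $V$ and $Z$ on its path;
\item[(ii)] if $V\in G_Z$ and $V\subseteq V'\subseteq Z$, then $V'\in G_Z$;
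\item[(iii)] the path of each chain of $\cB$ meets at most two groups.
\end{enumerate}
\end{lemma}

\begin{proof}
Repeatedly choose an inclusion-maximal unassigned interval $Z$ of the support. Let $G_Z$ consist of all $V\subseteq Z$ that lie on a common path with $Z$. Properties (i) and (ii) are immediate.

The groups are disjoint. Indeed, suppose $V\in G_Z\cap G_{Z'}$, where $Z'$ was chosen before $Z$. Then $Z$ and $Z'$ are nested, and the maximality of $Z'$ gives $V\subseteq Z\subseteq Z'$. By (ii), $Z$ had already been assigned, a contradiction.

Suppose a path contains $V_1\subsetneq V_2\subsetneq V_3$ from three different groups $G_{Z_1},G_{Z_2},G_{Z_3}$. By (ii),
\[
V_1\subseteq Z_1\subsetneq V_2\subseteq Z_2\subsetneq V_3.
\]
So $Z_1$ and $Z_2$ both lie on this path. Hence $Z_1\in G_{Z_2}$, a contradiction.
\end{proof}

\begin{lemma}\label{wrap}
If $g$ is forced and $x$ occurs exactly once in $g$, then $(g,x)$ is a gadget.
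\end{lemma}

\begin{proof}
Let $k_0,D_0$ be the constants of $g$. Given $r$, put $k=2k_0$ and $D=2^{r+2}D_0+r+1$. Let $\cC$ be a family of $k$-chains, and let $\cB$ consist of those that are not $r$-good. For each $c\in\cB$ fix a set $F(c)$ that witnesses this. Suppose for a contradiction that $|\cB|>Dw(\cC)$. Then also $|\cB|>Dw(\cB)$.

Apply Lemma~\ref{groups} to $\cB$. For each $V\in G_Z$ fix a chain $e_V\in\cB$ whose path contains $V$ and $Z$, and put
\[
E_V=F(e_V)\cup\{\lambda(e_V)\}.
\]
This set has at most $r+1$ letters. Each chain of $\cB$ has $2k_0+1$ intervals. By (iii) we can choose a $k_0$-subchain of it whose intervals lie in one group. By (ii), the whole path of the subchain lies in that group.

We thin out these subchains to prevent clashes of labels. First discard each subchain whose label belongs to $E_V$, where $V$ is its base. Subchains with the same base have distinct labels, so at most $(r+1)w(\cB)$ are discarded. Next choose a set $X$ of letters uniformly at random. Keep a remaining subchain with base $V$ if its label is in $X$ and $E_V\cap X=\emptyset$. Each is kept with probability at least $2^{-r-2}$. So we can fix $X$ for which more than $D_0w(\cB)$ subchains are kept.

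The groups partition the support of $\cB$. Hence for some $Z$, the kept subchains lying in $G_Z$ form a family $\cK$ with $|\cK|>D_0w(\cK)$. This family has a copy of $g$, and all intervals of the copy lie in $Z$. Let $V$ be the interval assigned to $x$. It is the base of a kept subchain, so $E_V\cap X=\emptyset$. All labels of the copy lie in $X$, and therefore outside $E_V$.

Replace the chain of $x$ by $e_V$, replace $V$ by the base of $e_V$, and lift the other chains. The base of $e_V$ is contained in $V$, and $x$ has no other occurrence, so this is a copy of $g$ in $\cC$. It lies in $Z$, hence in the top of $e_V$, and its other labels avoid $F(e_V)$. This contradicts the choice of $F(e_V)$.
\end{proof}

\subsection{Reducible words are forced}\label{s:forced}

\begin{proposition}\label{forced}
Every reducible word is forced.
\end{proposition}

\begin{proof}
A \emph{padding} of a word is obtained by inserting any number of new letters (possibly none), each exactly once. The word $x$ of length one is forced, with $k=D=0$. The following operations preserve being forced.
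\begin{enumerate}
\item[(F1)] Delete a non-first occurrence of a letter, or all occurrences of a letter.
\item[(F2)] Replace the first occurrence of $x$ by a padding of $x^j$ that begins with $x$, where $j\ge1$.
\item[(F3)] Replace the first occurrence of $x$ by a forced word $Q'xQ''$, where all letters of $Q'Q''$ are new.
\end{enumerate}
Here (F1) is immediate, and (F3) follows from Lemmas~\ref{subst} and~\ref{wrap}. By Lemmas~\ref{subst} and~\ref{xyx} we may replace the first $x$ by $xyx$ with $y$ new. By (F1) we may therefore replace it by $xy$ or by $xx$. Repeating these two steps gives (F2).

We prove by induction on $\|z\|$ that every padding of a nonempty reducible word $z$ is forced. By (F2), every word of distinct letters is forced. Applying (F2) to its last letter gives every padding of $a^j$. This settles the case $\|z\|=1$.

Now let $z=A'Q'a^jQ''A''$ be a split into reducible parts $A$ and $Q$. A padding of $z$ can be written as
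\[
\tilde A'\,\tilde Q'\,P\,\tilde Q''\,\tilde A'',
\]
where the tildes denote paddings. Here $P$ is empty if $j=0$, and otherwise $P$ is a padding of $a^j$ that begins with $a$. If $j=0$, take $a$ to be a new letter.

The word $\tilde Q'a\tilde Q''$ is a padding of $Q$. The word $\tilde A'a\tilde A''$ is a padding of $A$ if $j=0$. If $j>0$ it is a padding of $A'aA''$, which is reducible by Lemma~\ref{basic}(a). So both words are forced by induction. By (F3), $\tilde A'\tilde Q'a\tilde Q''\tilde A''$ is forced. Finally replace the displayed $a$ by $P$, using (F1) or (F2).
\end{proof}

\subsection{Proof of Theorem~\ref{upper}}

\begin{lemma}\label{extract}
Let $S$ be a concatenation of $m$ blocks on $n$ letters, where $m$ is a power of two, and let $k\ge1$. There are a family of $k$-chains of $S$ and a family of $k$-chains of $S^R$ that together have at least $|S|/4^k-n$ chains. All their bases have size one.
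\end{lemma}

\begin{proof}
Cut the list of blocks containing each letter into \emph{pieces} of $4^k$ consecutive entries, discarding the remainder. There are at least $|S|/4^k-n$ pieces. Call an interval \emph{branching} for a piece if both its halves meet the piece. Its midpoint then lies between the ends of the piece. So different pieces of one letter share no block and no branching interval.

For each piece, start at $\{1,\dots,m\}$ and descend to a single block, always entering a half that contains at least half of the remaining entries of the piece. The number of remaining entries drops only at branching intervals, and then by a factor of at most two. So we pass at least $2k$ branching intervals, and at $k$ of them we turn the same way. If these turns are to the left, the $k$ intervals and the final block form a $k$-chain of $S$. If they are to the right, their reflections form a $k$-chain of $S^R$.
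\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
Add empty blocks to make $m$ a power of two, which at most doubles it. Apply Proposition~\ref{forced} to $u$ with $u_0=u$, and to $v^R$ with $u_0=v^R$. Choose $k\ge1$ and $D$ that work for both. The word $S$ avoids $u$, and $S^R$ avoids $v^R$. So by \eqref{weight}, each of the two families in Lemma~\ref{extract} has at most $4Dm$ chains. Thus $|S|\le4^k(n+8Dm)$, which proves the first claim for some integer $C$.

A $2C$-sparse word $S$ is a concatenation of at most $|S|/(2C)+1$ blocks. If it avoids $u$ and $v$, the first claim gives $|S|\le2C(n+1)$. Lemma~\ref{sparse} now gives $\Ex(\{u,v\},n)=O(n)$.
\end{proof}

Taking $v=u$ proves the first half of Theorem~\ref{main}.

\section{The lower bound}

We use a variant of the Hart--Sharir construction, of the ``preshuffle'' type studied by Pettie \cite{P15}. These words may contain $ababa$. The new fact is that all their $ababa$-free subsequences are reducible.

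Fix an integer $s\ge4$. For $i\ge1$ and $j\ge0$ we define a word $H(i,j)$, divided into \emph{live} and \emph{dead} blocks. Every live block has length $j$.
\begin{itemize}
\item $H(1,j)$ is one live block of $j$ letters.
\item For $i\ge2$, $H(i,0)$ consists of $s$ empty live blocks.
\item Let $i\ge2$ and $j\ge1$. Put $L=H(i,j-1)$, let $l$ be its number of live blocks, and put $T=H(i-1,l)$. To form $H(i,j)$, keep the dead blocks of $T$ and replace each live block $a_1\cdots a_l$ of $T$ by its \emph{expansion}. The expansion is a duplicate of $L$ on new letters, with $a_t$ inserted at the front of its $t$-th live block for each $t$, followed by the dead block $a_1\cdots a_l$.
\end{itemize}
By induction, each letter occurs exactly $i$ times, the live blocks consist exactly of the first occurrences, and every dead block has length at least $s$.

\subsection{Structure of the construction}

A \emph{dead position} is a position in a dead block. We write $p<q$ if position $p$ is to the left of position $q$.

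\begin{lemma}\label{structure}
For each $H(i,j)$ there is a linear order $\prec$ on the dead positions, and for each dead position $p$ there is a factor $W(p)$, with the following properties.
\begin{enumerate}
\item[(H1)] On the dead positions of any one letter, $\prec$ agrees with $<$.
\item[(H2)] If $a$ precedes $b$ in a live block, and $p,q$ are dead positions of $a,b$ respectively, then $q<p$ and $q\prec p$.
\item[(H3)] $W(p)$ ends immediately before $p$ and cuts no live block. It contains the first occurrence of the letter at $p$, and the first occurrence of every letter that occurs in $W(p)$.
\item[(H4)] Let $p\le p^*$ be dead positions of $a$. Suppose $b\ne a$ occurs in $W(p)$, and also at a dead position $q>p$ with $q\prec p^*$. Then $q<p^*$, and within $W(p)$ every $a$ precedes every $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
We follow the recursion. The base cases have no dead positions. In the recursive case there are three kinds of dead position. \emph{Inner} positions lie in the duplicates of $L$. \emph{New} positions lie in the dead blocks that end the expansions. \emph{Outer} positions are the dead positions of $T$.

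In the order $\prec$, put all inner positions first, then all new ones, then all outer ones. Order the inner positions one duplicate at a time, each as in $L$. Order the new positions from left to right, and the outer positions as in $T$. Then (H1) is clear.

In (H2), if both letters belong to a duplicate of $L$, use induction. Otherwise $a$ is the inserted letter. The dead positions of $b$ are inner positions of this duplicate. Those of $a$ are new or outer, and lie to the right of the duplicate. So (H2) holds.

We now define $W(p)$ and check (H4). In each case (H3) is immediate from the definition and induction.

\emph{Case 1: $p$ is inner.} Take the factor given by induction in the duplicate of $L$, together with the letters inserted in its live blocks. If $b$ belongs to this duplicate, (H4) follows by induction. Otherwise $q$ is new or outer while $p^*$ is inner, so $q\prec p^*$ is impossible.

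\emph{Case 2: $p$ is new.} Say $a=a_t$ in the expansion of $a_1\cdots a_l$. Let $W(p)$ be the part of this expansion before $p$. Since $b$ occurs both in $W(p)$ and after $p$, we have $b=a_{t'}$ for some $t'\ne t$.

If $t'<t$, then $q$ is outer. As $q\prec p^*$, the position $p^*$ is outer too. But then (H2) for $T$ gives $p^*\prec q$, a contradiction. So $t'>t$. Each of $a,b$ then occurs once in $W(p)$, with $a$ first.

The position $q$ is either outer, or new and to the right of $p$. Hence $p\prec q\prec p^*$, so $p^*\ne p$ and $p^*$ is outer. If $q$ is new, it lies in the same block as $p$, and so $q<p^*$. If $q$ is outer, then $q<p^*$ by (H2) for $T$.

\emph{Case 3: $p$ is outer.} Take the factor given by induction in $T$, and expand its live blocks. Since $b$ occurs both in $W(p)$ and after $p$, it is a letter of $T$. By (H3) for $T$, the expansion of its live block lies in $W(p)$. So $q$ is outer, as is $p^*$.

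By (H4) for $T$ we have $q<p^*$, and every $a$ precedes every $b$ in the unexpanded factor. Expansion preserves this unless $a$ and $b$ lie in the same live block of $T$, with $a$ first. In that case (H2) for $T$ would give $q<p$, a contradiction.
\end{proof}

\begin{proposition}\label{hassplit}
Let $z$ be a subsequence of $H(i,j)$ that avoids $ababa$ and has at least two distinct letters. Then $z$ has a split.
\end{proposition}

\begin{proof}
If some letter has only one run in $z$, that run is the part $Q$ of a split. So assume that every letter has at least two runs. Mark the positions of $H(i,j)$ that form $z$. Let $p^*$ be the $\prec$-largest marked dead position, and let $a$ be its letter. Let $p$ be the position at which the second run of $a$ in $z$ begins. Then $p$ is dead, and $p\le p^*$ by (H1).

The marked positions in $W(p)$ form a factor $X$ of $z$. By (H3), $X$ contains the first run of $a$ and no other $a$. It also contains the nonempty stretch between the first two runs of $a$.

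Let $b\ne a$ occur in $X$. By (H3), $b$ does not occur before $X$. Suppose $b$ has a marked position $q$ after $X$. Then $q$ is dead, $q>p$, and $q\prec p^*$. By (H4), the first marked $a$, a marked $b$ in $X$, and the positions $p<q<p^*$ spell $ababa$. This is a contradiction.

So every letter of $X$ other than $a$ occurs only in $X$. Hence $X$ is the middle factor of a split of $z$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{main}}

Put $f_1(x)=2^x$ and $f_{i+1}(x)=f_i^{(x)}(x)$, where the superscript denotes iteration. Take $\alpha(n)=\min\{i:f_i(i)\ge n\}$. The usual versions of the inverse Ackermann function differ from this one by $O(1)$.

Let $N(i,j)$ be the number of live blocks of $H(i,j)$. Then $N(1,j)=1$, and for $i\ge2$,
\[
N(i,0)=s,\qquad N(i,j)=N(i,j-1)\,N\bigl(i-1,N(i,j-1)\bigr).
\]
We claim that $N(i,j)\le f_i(3j)$ for $j\ge s$. This is clear for $i=1$. For $i\ge2$ put $f=f_{i-1}$. For $x\ge s\ge4$, induction gives
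\[
xN(i-1,x)\le xf(3x)\le f(f(x))^2\le f^{(3)}(x).
\]
Hence $N(i,j)\le f^{(3j)}(s)\le f_i(3j)$, as claimed. So for $i\ge3s$, the number $n_i$ of letters of $H(i,s)$ satisfies
\begin{equation}\label{size}
n_i=sN(i,s)\le f_i(i)^2\le f_{i+1}(i+1).
\end{equation}

Now suppose that $u$ or $u^R$ is irreducible. Since $\Ex(u,n)=\Ex(u^R,n)$, we may assume that $u$ is. Put $r=\|u\|\ge2$.

If $u$ contains $ababa$, take a $2$-sparse $ababa$-free word on at most $n$ letters of length $\Omega(n\alpha(n))$ \cite{HS}. By Lemma~\ref{sparse} it has an $r$-sparse subsequence of proportional length, and this avoids $u$.

Suppose instead that $u$ avoids $ababa$. Put $s=2r$ and, for large $n$, put $i=\alpha(n)-2$. By \eqref{size}, $n_i<n$. Let $S$ be the concatenation of $\lfloor n/n_i\rfloor$ duplicates of $H(i,s)$ on disjoint alphabets. It has at most $n$ letters and length at least $in/2$.

By Lemma~\ref{basic}(b), $u$ has a subsequence $z$ with at least two distinct letters and no split. By Proposition~\ref{hassplit}, no single duplicate contains $z$. Any subsequence of $S$ that meets more than one duplicate has a split. So $S$ avoids $z$, and hence avoids $u$.

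Finally, scan $S$ and delete each occurrence whose letter is among the last $r-1$ kept. This deletes at most $r-1$ occurrences from each block, and every block has length at least $2r$. The result is an $r$-sparse word of length at least $in/4$ that avoids $u$. Thus $\Ex(u,n)=\Omega(n\alpha(n))$. \qed

\section{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor}]
A split is specified by four cut points, so we can search for one in polynomial time. By Lemma~\ref{basic}(b) we may recurse on the parts of any split we find, and fewer than $\|u\|$ splits are made in all. This proves (a). Parts (b) and (c) follow from Theorem~\ref{main} and Lemma~\ref{basic}.

For (d), by Theorem~\ref{main} and Lemma~\ref{basic}(a), it suffices to check three statements. The \emph{span} of a letter is the factor from its first to its last occurrence.

\emph{$M_t$ has no split.} Suppose it has one, with middle factor $X=Q'a^jQ''$. No two adjacent letters of $M_t$ are equal, so $j\le1$. Thus at most one occurrence in $X$ does not belong to $Q$, and such an exceptional occurrence is a first occurrence. Also $X$ contains the span of every letter of $Q$.

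The span of $b$ contains the second occurrence of every $x_i$. So $b$ is not in $Q$, since otherwise $A$ would be empty. The span of $x_{i+1}$ contains the second $x_i$, so $x_1$ is in $Q$. The first $b$ lies in the span of $x_1$ and is therefore the exceptional occurrence. The span of $x_i$ contains the first $x_{i+1}$, so every $x_i$ is in $Q$. But the span of $x_{t+1}$ contains the second $b$, a contradiction.

\emph{$M_t^R$ is reducible.} Use Lemma~\ref{basic}(c) to split off $x_1,b,x_2,\dots,x_t$ in turn. Only $x_{t+1}$ remains.

\emph{Deleting any occurrence from $M_t$ leaves a reducible word.} If we delete an occurrence of $x_{t+1}$, then every letter occurs twice and Lemma~\ref{basic}(c) applies. Otherwise some letter $y$ is left with a single occurrence, which we split off.

If $y=b$, split off $x_1,\dots,x_t$ in turn, using at each step the factor $x_hx_{h+1}x_h$. Only $x_{t+1}$ remains. If $y=x_i$, split off $x_{i+1},\dots,x_t$ in the same way. The letter $x_t$ is now absent, so the first two occurrences of $x_{t+1}$ are adjacent. Every letter has at most two runs, and Lemma~\ref{basic}(c) applies.
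\end{proof}

\begin{proof}[Proof of Theorem~\ref{pair}]
We have just seen that $(abcacbc)^R=M_1^R$ is reducible. By Lemma~\ref{basic}(a), so is $(abcaccbc)^R$. The second bound now follows from Theorem~\ref{upper}, together with Lemma~\ref{sparse} applied to $ababa$.

For the first bound, let $S$ avoid $ababa$ and $abcacbc$, and have $n$ letters and $m$ blocks, with $m$ a power of two. As in the proof of Theorem~\ref{upper}, it suffices to show $|S|=O(n+m)$.

Delete the first occurrence of each letter, and apply Lemma~\ref{extract} with a sufficiently large constant $k\ge2$. The resulting chains are also chains of $S$ or of $S^R$. Since $S^R$ avoids the reducible word $M_1^R$, Proposition~\ref{forced} shows that the family in $S^R$ has size $O(m)$. It remains to bound the family $\cC$ in $S$ by $O(m)$.

No two chains of $\cC$ have the same pair $(I_0,I_1)$. Otherwise their two labels would both occur before $I_0$, in $I_0$, in $I_1^+$, and after $I_1$. This is a $(2,4)$-formation, and it contains $ababa$.

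Form a word $S'$ whose letters are intervals. Its $t$-th block lists the intervals $I_1$ of the chains with base $\{t\}$. Then $S'$ has $m$ blocks, fewer than $m$ letters, and length $|\cC|$. By Theorem~\ref{upper} and Lemma~\ref{basic}(c), it is enough to show that $S'$ avoids $a^2b^4a^4b^2$.

If it does not, then $S'$ has a subsequence $YZZYYZ$ with $Y\ne Z$ that lies in six different blocks. The intervals $Y$ and $Z$ intersect, so they are nested. Both $YZZY$ and $ZYYZ$ occur. So, exchanging the names if necessary, we may assume that $Y\subsetneq Z$ and that $YZZY$ occurs in blocks $t_1<t_2<t_3<t_4$. These blocks all lie in $Y^-$, and $Y\subseteq Z^-$.

Let $a,b,c$ be the labels of the corresponding chains with bases $\{t_1\},\{t_2\},\{t_3\}$. The last two chains share $Z$, so $b\ne c$. The letter $a$ occurs in $Y^+$. The letters $b$ and $c$ both occur in $Z^+$ and again after $Z$. In $Z^+$ the letter $c$ must precede $b$, or else $S$ has the subsequence $bcbcb$. Hence $S$ has the subsequence $abcacbc$. If $a\in\{b,c\}$, this subsequence contains $ababa$. Otherwise it is the second forbidden word. Both cases are contradictions.
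\end{proof}

\end{document}
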